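\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\hC}{\widehat{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ho}{Ho}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{\textbf{Brane operations and the moduli of vacua of extended field theories}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which geometries can underlie a once-extended oriented topological field theory with values in $\mathbb{Z}/2$-graded dg-categories over $\CC$. From dimension four on, the brane operations force the line operators to be the perfect complexes on a smooth and proper Deligne--Mumford stack with trivial canonical bundle. We prove that in dimension at least five this stack is flat: each of its components is covered by an abelian variety. The same holds in dimension four when the category of the torus is unipotent. In dimension three, we prove that a unipotent theory lives on a compact holomorphic symplectic algebraic space, which is a converse to the construction of Rozansky and Witten. The proofs use the formality of the little disks operad in the direction opposite to quantization.
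\end{abstract}

\tableofcontents

\section*{Introduction}

The little disks operad $E_k$ acts on the sphere $S^{k-1}$ through cobordisms. In \cite{to}, To\"en recovered this action from the operad itself. He used it to construct an $E_k$-monoidal structure, the \emph{brane operations}, on the derived category of the space of maps from $S^{k-1}$ to a variety $X$. Together with formality, this describes the monoidal deformations of the derived category of $X$ by polyvector fields, as Kapustin had conjectured on the basis of Rozansky--Witten theory \cite{kap}.

In that work the space $X$ is given in advance, and only the simplest cobordisms are used. We take up two questions which this leaves open.
\begin{enumerate}
\item When does an abstract dg-category with brane operations come from a space?
\item Which spaces occur when the operations are part of a whole topological field theory?
\end{enumerate}

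\begin{center}\textbf{Field theories and their vacua}\end{center}

Let $\Lambda=\CC[u^{\pm1}]$, with $u$ of degree $2$. Consider the $(\infty,2)$-category of closed oriented $(d-2)$-manifolds, cobordisms, and cobordisms between cobordisms. A \emph{field theory of dimension $d$} is a symmetric monoidal functor $Z$ from it to the $(\infty,2)$-category of $\Lambda$-linear dg-categories and bimodules.

The dg-category $Z(S^{d-2})$ is the category of \emph{line operators}, and the brane operations make it $E_{d-1}$-monoidal. In the Rozansky--Witten model of a compact holomorphic symplectic manifold $X$ we have $d=3$, and the line operators form the $2$-periodic derived category of $X$. One calls $X$ the moduli space of vacua.

Our main result needs two notions. A \emph{periodic stack} $\XX$ is a smooth Deligne--Mumford stack $X$ with a sheaf of commutative dg-algebras whose homotopy sheaves are $\OO_X[u^{\pm1}]$ (definition \ref{dstack}). A braided dg-category is \emph{unipotent} if it is indecomposable and the pure braid groups act unipotently on it (definition \ref{duni}).

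\begin{thm}{(See \ref{tflat} and \ref{trw})}\label{ti1}
Let $Z$ be a field theory of dimension $d$ and let $C=Z(S^{d-2})$.
\begin{enumerate}
\item If $d\geq4$, then $C\simeq\Perf(\XX)$ for a periodic stack whose underlying stack $X$ is smooth and proper, with trivial canonical bundle.
\item If $d\geq5$, or if $d=4$ and $Z(S^1\times S^1)$ is unipotent, then each connected component of $X$ has a finite \'etale cover by an abelian variety.
\item If $d=3$ and $C$ is unipotent, then $C\simeq\Perf(\XX)$, where $X$ is a smooth and proper algebraic space with a holomorphic symplectic form. The inverse of this form is the leading term of the braiding.
\end{enumerate}
These equivalences respect the unit and the tensor product.
\end{thm}

So the Rozansky--Witten model has no analogue with a curved compact target in dimension five or more. No K3 surface, and no simply connected Calabi--Yau variety of positive dimension, is the space of vacua of such a theory.

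In dimension three, part (3) says that the symplectic hypothesis of Rozansky and Witten is forced by the axioms. The unipotence assumption in (3) is also necessary for its conclusion (see \S1.3).

\begin{center}\textbf{From operations to spaces}\end{center}

The theorem rests on the following answer to the first question. It will be applied both to $Z(S^{d-2})$ and to $Z(S^1\times S^{d-3})$.

\begin{thm}{(See \ref{pdeq} and \ref{tgeo})}\label{ti2}
Let $C$ be a smooth and proper $\Lambda$-linear dg-category with a rigid $E_k$-monoidal structure. Assume that $k\geq3$, or that $k=2$ and $C$ is unipotent. Then $C\simeq\Perf(\XX)$ for a smooth and proper periodic stack $\XX$, compatibly with the unit and the tensor product.
\end{thm}

In \cite{to}, formality turns Poisson structures into $E_k$-monoidal ones. Here it is used backwards, to remove the Poisson bracket from $C$ and obtain a symmetric monoidal structure. A growth estimate then provides points of $C$, and their formal neighbourhoods turn out to be smooth. We algebraize these neighbourhoods, keeping only finitely many of the coherences. The others are recovered from the rigidity of separable algebras.

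The remaining cobordisms enter afterwards. For $d\geq4$ they produce a fibration $Y\to X$ between two Calabi--Yau stacks, whose relative coherent cohomology contains $\Omega^1_X$ as a subquotient. Hodge theory then makes $\Omega^1_X$ flat. For $d=3$, the Hopf link makes the braiding non-degenerate at each point.

\begin{center}\textbf{What remains open}\end{center}

Theorem \ref{ti1} restricts the spaces of vacua. It does not classify the theories themselves. We do not construct a theory with $d\geq4$ and $\dim X>0$. We do not know whether the unipotence assumption can be dropped in part (2) when $d=4$. For $d=3$ we say nothing about theories which are not unipotent, such as those of Reshetikhin and Turaev.

\begin{center}\textbf{Relations to other works}\end{center}

For field theories with values in ordinary linear categories, the line operators are semisimple. This is due to Bartlett, Douglas, Schommer-Pries and Vicary in dimension three \cite{bdsv}, and to Reutter in dimension four \cite{reu}. Their arguments do not apply to $\mathbb{Z}/2$-graded dg-categories, and theorem \ref{ti1} describes what replaces semisimplicity there.

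The passage from a symplectic form to a braiding, which part (3) reverses, is due to Rozansky--Witten \cite{rw} and Roberts--Willerton \cite{row}. Part (2) may be compared with Lu's theorem that complete special K\"ahler manifolds are flat \cite{lu}. The Hodge-theoretic argument in its proof is familiar from the Beauville--Bogomolov decomposition.

Removing a unipotent braiding by means of an associator is an idea of Drinfeld \cite{dr}, used for abelian categories by Etingof and Gelaki \cite{eg}. The fibre functors of \S3 adapt the method of Deligne \cite{de}. We rely on Balmer's view of separable algebras as \'etale maps \cite{ba} and on Ramzi's lifting theorem \cite{ra}. That a smooth and proper derived category should force algebraicity goes back to To\"en and Vaqui\'e, for compact complex manifolds \cite{tv2}. For a recent account of the infinitesimal theory of $E_k$-monoidal categories, see \cite{ch}.

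\begin{center}\textbf{Organisation of the present work}\end{center}

The first section fixes the definitions. The second one replaces braided structures by symmetric ones. The third and fourth construct points and \'etale charts, and the fifth glues the charts into a proper stack. The last section applies this to field theories.

\bigskip

\textbf{Notations and conventions:} A \emph{dg-category} is a small, idempotent complete, $\Lambda$-linear stable $\infty$-category. Its category of modules is $\hC=\mathrm{Ind}(C)$. Functors are $\Lambda$-linear and tensor products are derived. A \emph{cdga} is a commutative algebra over $\Lambda$. For an ordinary $\CC$-algebra $B$ we write $B\Lambda=B\otimes_\CC\Lambda$. We identify graded $\pi_*\Lambda$-modules with super vector spaces, and call an object \emph{even} if its $\pi_1$ vanishes.

\section{Preliminaries}

\subsection{Saturated dg-categories}

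A dg-category is \emph{saturated} if it is smooth and proper. We use the following standard facts \cite{tv1}.
\begin{itemize}
\item A saturated $C$ is generated, as a thick subcategory, by one object $G$.
\item An object $N\in\hC$ is compact if and only if $\Hom(G,N)$ is perfect.
\item We have $\mathrm{Fun}(C,D)\simeq C^{op}\otimes D$. In particular, every functor $C\to\Perf(\Lambda)$ is corepresentable.
\item Tensor products of saturated dg-categories are saturated.
\end{itemize}

A monoidal dg-category is \emph{rigid} if all of its objects have left and right duals. We write $\Gamma=\Hom(\un,-)$. We denote by $m:\hC\otimes\hC\to\hC$ the product and by $m^R$ its right adjoint, and we put
$$\Delta=m^R(\un),\qquad L=m(\Delta).$$
The counit is a morphism $\varepsilon:L\to\un$. These data depend only on $\un$ and on the functor $m$.

\subsection{Periodic stacks}

A cdga $R$ is \emph{smooth} if it is even and $\pi_0R$ is a smooth $\CC$-algebra of finite type. An $R$-module is then perfect if and only if its homotopy is finitely generated. A closed point of $\Spec\pi_0R$ gives a morphism $R\to\Lambda$, obtained by localizing and killing a regular system of parameters.

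\begin{df}\label{dstack}
A \emph{periodic stack} $\XX$ is given by a cosimplicial object $R^\bullet$ in smooth cdgas, such that $\Spec\pi_0R^\bullet$ is the nerve of an \'etale groupoid. The quotient of this groupoid is the \emph{underlying stack} $X$. We put $\QCoh(\XX)=\Tot\Mod_{R^\bullet}$, and we let $\Perf(\XX)$ be its subcategory of dualizable objects.
\end{df}

An object $N$ of $\QCoh(\XX)$ has quasi-coherent homotopy sheaves $\pi_qN$ on $X$. It is dualizable if and only if they are coherent. There is a descent spectral sequence
$$H^p(X,\pi_qN)\Rightarrow\pi_{q-p}\Gamma(N).$$
If $X$ is separated, it has finite cohomological dimension, and so $\Gamma$ commutes with colimits.

\subsection{Unipotent braidings}

\begin{df}\label{duni}
A saturated $E_2$-monoidal dg-category $C$ is \emph{unipotent} if the following two conditions hold.
\begin{enumerate}
\item The dg-category $C$ is non-zero and is not a product of two non-zero dg-categories.
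\item For every $n$, the elements $\gamma-1$, for $\gamma$ a pure braid on $n$ strands, generate a nilpotent subalgebra of $\pi_0\End(G^{\otimes n})$.
\end{enumerate}
\end{df}

Suppose that $X$ is a connected proper algebraic space. The endomorphisms of the $n$-fold product of $\Perf(\XX)$ are the sections of a sheaf of algebras with homotopy sheaves $(\bigwedge T_X)^{\otimes n}[u^{\pm1}]$. They therefore form a local ring. Pure braids act trivially on $\un^{\otimes n}$, so every $E_2$-monoidal structure on $\Perf(\XX)$ with the usual unit and product is unipotent.

\section{Dequantization of the operations}

Let $\widehat{\mathfrak t}_n$ be the completed Drinfeld--Kohno Lie algebra over $\mathbb{Q}$, with generators $t_{ij}$. We use formality in the following form \cite{dr,ta,fr}. A rational associator gives an equivalence between the rational completion of the unital operad $E_2$ and the operad of classifying spaces $B\exp\widehat{\mathfrak t}_n$.

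\begin{prop}\label{pdeq}
Let $C$ be a saturated rigid $E_2$-monoidal dg-category. Assume that it is unipotent, or that its structure extends to an $E_3$-monoidal one. Then $C$ has a rigid symmetric monoidal structure with the same unit and the same product. Moreover, the product has a natural endomorphism $t$ such that:
\begin{enumerate}
\item $t$ is symmetric, and $t_{M\otimes N,P}=t_{13}+t_{23}$;
\item every pure braid acts on an $n$-fold product by a polynomial in the $t_{ij}$.
\end{enumerate}
If $\phi:C\to D$ is an $E_2$-monoidal functor between two such categories, the symmetric structures can be chosen so that $\phi$ is symmetric monoidal.
\end{prop}

\textit{Proof:} \textbf{Step 1:} Let $\mathcal E$ be the endomorphism $\infty$-operad of $C$, so that $\mathcal E(n)$ is the space of functors $C^{\otimes n}\to C$. The monoidal structure is a morphism $E_2\to\mathcal E$. Fix a point of $E_2(n)$, with image $f$. The group $\pi_1(\mathcal E(n),f)$ is the group of units of the finite-dimensional algebra $\pi_0\End(f)$. It acts by conjugation on the groups $\pi_i(\mathcal E(n),f)=\pi_{i-1}\End(f)$, for $i\geq2$.

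Let $J\subset\pi_0\End(f)$ be the non-unital subalgebra generated by the elements $\gamma-1$. In the $E_3$ case we have $J=0$, because $E_3(n)$ is simply connected. In the unipotent case, each $j\in J$ is nilpotent on a generator of $C^{\otimes n}$. Invertibility can be tested on a generator, so $j-\lambda$ is invertible for all $\lambda\neq0$, and $j$ is nilpotent. In both cases $J$ is a nilpotent algebra. Hence $U=1+J$ is a uniquely divisible nilpotent group, which acts unipotently on the higher homotopy groups.

Let $\mathcal E^u(n)$ be the connected covering of the component of $f$ with fundamental group $U$. It is a nilpotent rational space, and $E_2(n)\to\mathcal E(n)$ lifts to it. Operadic compositions and permutations induce morphisms of algebras which preserve pure braids, and so they preserve the groups $U$. A pointed map lifts in at most one way to pointed connected coverings. We thus obtain morphisms of $\infty$-operads
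$$E_2\longrightarrow\mathcal E^u\longrightarrow\mathcal E.$$

\textbf{Step 2:} The Bousfield--Kan rational completion preserves finite products, and it does not change nilpotent rational spaces \cite{bk}. So $E_2\to\mathcal E^u$ extends to a morphism $B\exp\widehat{\mathfrak t}\to\mathcal E^u$.

The base points form a morphism from the commutative operad to $B\exp\widehat{\mathfrak t}$. By composition we get a symmetric monoidal structure on $C$, with the same unit and product. On fundamental groups we have the extensions of the braid actions to the Malcev completions. Let $t$ be the image of $t_{12}$. Then (1) holds because it holds in $\widehat{\mathfrak t}$, and (2) holds because $J$ is nilpotent.

\textbf{Step 3:} We check that the new structure is rigid. In the $E_3$ case $U$ is trivial, so the monoidal category $\Ho(C)$ is unchanged.

In the unipotent case, take the old evaluation and coevaluation maps, and form the two zigzag composites with the new associator. Each of them defines a natural endomorphism of the identity of $\Ho(C)$, which commutes with shifts and is the identity on $\un$. The generalized eigenspaces of such an endomorphism decompose $C$ as a product. As $C$ is indecomposable, the only eigenvalue is $1$. The zigzag composites are therefore invertible, and every object is dualizable.

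For the last assertion, apply the same argument to the endomorphism operad of $\phi$, viewed as an object of the arrow category. The algebra $\pi_0\End(f)$ is replaced by the $\pi_0$ of a fibre product of endomorphism algebras. This is again finite-dimensional, and an element of it is invertible as soon as its images for $C$ and for $D$ are. \hfill$\Box$

\section{Fibre functors}

Until the end of \S5, we let $C$ be a saturated rigid symmetric monoidal dg-category. A \emph{point} of $C$ is a symmetric monoidal functor $C\to\Perf(\Lambda)$. A commutative algebra $B\in\hC$ is \emph{conservative} if $B\otimes N=0$ implies $N=0$. We use the same word for finite families of algebras and for morphisms of cdgas.

\begin{lem}\label{lschur}
Every $M\in C$ is killed by some Schur functor $S_\lambda$.
\end{lem}

\textit{Proof:} Let $\ell(N)$ be the rank of $\pi_*\Gamma(N)$, and put $E=M\otimes M^\vee$. The object $E\otimes G$ is a retract of an iterated extension of $r$ shifts of $G$, for some $r$. The same holds for $\un$, with some $r'$. Hence
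$$\ell(E^{\otimes n})\leq r'\ell(E^{\otimes n}\otimes G)\leq r'r^n\ell(G).$$
If no Schur functor of degree $n$ kills $M$, then $\CC[\Sigma_n]$ injects into $\pi_0\End(M^{\otimes n})=\pi_0\Gamma(E^{\otimes n})$. This gives $n!\leq r'r^n\ell(G)$, which is false for large $n$. \hfill$\Box$

\begin{lem}\label{lsplit}
Let $\mathcal D$ be the category of modules over a commutative algebra in $\hC$. Let $M\in\mathcal D$ be a compact object killed by a Schur functor. There is a commutative algebra $B_M\in\mathcal D$ such that:
\begin{enumerate}
\item $B_M$ is a direct summand of the $B_M$-module $B_M\otimes M$;
\item for $n$ large, $\Sym^nM\otimes\Sym^nM^\vee$ is a direct summand of $B_M$.
\end{enumerate}
\end{lem}

\textit{Proof:} Let $S=\Sym(M\oplus M^\vee)$, with bigraded pieces $S^{a,b}$. Let $\delta:\un\to S^{1,1}$ be the coevaluation, and put $B_M=S[\delta^{-1}]$. The tautological maps $S\to S\otimes M\to S$ compose to multiplication by $\delta$. This proves (1).

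The part of $B_M$ of degree $a-b=0$ is the colimit of the maps $\delta:S^{n,n}\to S^{n+1,n+1}$. For (2) it is enough to see that these maps are split injective for large $n$.

Let $e\in\pi_0\End(\un)$ be the dimension of $M$. The dimension of $S_\lambda M$ is a non-zero rational multiple of $\prod(e+c)$, where $c$ runs over the contents of the boxes of $\lambda$. This product vanishes for some $\lambda$, so $e+n$ is invertible for large $n$.

Let $\partial:S^{n+1,n+1}\to S^{n,n}$ be the contraction. On $S^{n,n}$ we have
$$\partial\delta-\delta\partial=e+2n.$$
Indeed, this is an identity between walled Brauer diagrams with coefficients in $\mathbb{Q}[e]$, and it holds for all vector spaces. If a polynomial $p(T)$ kills $\partial\delta$ on $S^{n-1,n-1}$, then $Tp(T)$ kills $\delta\partial$ on $S^{n,n}$. By induction, $\partial\delta$ is killed on $S^{n,n}$ by
$$\prod_{j=0}^n\big(T-(j+1)(e+2n-j)\big).$$
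For large $n$ the constant term of this polynomial is invertible, and hence so is $\partial\delta$. \hfill$\Box$

\begin{prop}\label{pfib}
\begin{enumerate}
\item There are a cdga $S$ and a conservative, colimit preserving, symmetric monoidal functor $\hC\to\Mod_S$.
\item For each non-zero $M\in C$ there is a point $x$ with $x(M)\neq0$.
\end{enumerate}
\end{prop}

\textit{Proof:} Let $\mathcal D$ and $M$ be as in lemma \ref{lsplit}, with $S_\lambda M=0$. We claim that there is a finite conservative family of commutative algebras $B_i\in\mathcal D$, such that each $B_i\otimes M$ is a finite sum of shifts of $B_i$. We argue by induction on $|\lambda|$. If $\lambda$ is empty, then $\mathcal D=0$.

Otherwise, take $n$ large. Let $B'$ be the finite localization of $\un$ away from $\Sym^nM\oplus\Sym^n(M[1])$. The family $(B_M,B_{M[1]},B')$ is conservative. Indeed, an object killed by the first two algebras is killed by $\Sym^nM\oplus\Sym^n(M[1])$, by lemma \ref{lsplit}, and so it is $B'$-local.

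Over $B'$, both $\Sym^nM$ and $\bigwedge^nM$ vanish. So do all Schur functors of large degree \cite[\S1]{de}. Hence a tensor power of $M$ vanishes, and so does $M$, which is dualizable.

Over $B_M$ and over $B_{M[1]}$, the object $M$ is the sum of a shift of the unit and of a compact object $M'$. By the branching rule we have $S_\mu M'=0$, where $\mu$ is $\lambda$ with one box removed. The claim follows by induction.

Apply the claim to $G$, and let $B=\prod B_i$. The category $\Mod_B(\hC)$ is generated by $B$, so it is $\Mod_S$ with $S=\Gamma(B)$. This proves (1).

For (2), apply the claim to $M$, choose $i$ with $B_i\otimes M\neq0$, and apply the claim again to $B_i\otimes G$. We obtain a symmetric monoidal functor $C\to\Perf(S)$, with $S\neq0$, which sends $M$ to a non-zero sum of shifts of $S$. All the algebras used are countable colimits of compact objects, so $\pi_*S$ has countable dimension.

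It remains to find a morphism $S\to\Lambda$. Attaching a commutative cell along an odd class gives a non-zero cdga, since $\Lambda[\xi]\to\Lambda$ is conservative for $\xi$ odd. For $f\in\pi_0S$ there is a $\lambda\in\CC$ such that $f-\lambda$ is not invertible. Otherwise the inverses would be uncountably many linearly independent elements. Killing $f-\lambda$ then gives a non-zero cdga. Both operations preserve countability. After countably many of them we reach a non-zero cdga with homotopy $\CC[u^{\pm1}]$, which is $\Lambda$. \hfill$\Box$

\section{Weak points and charts}

A symmetric monoidal functor involves infinitely many coherences, so it need not descend along a filtered colimit of rings. We therefore work with a finite part of the structure.

\begin{df}
A \emph{weak point} of $C$ over a cdga $R$ is a functor $F:C\to\Perf(R)$, together with natural equivalences
$$F(-)\otimes_RF(-)\simeq F(-\otimes-),\qquad R\simeq F(\un).$$
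The associativity, symmetry and unit diagrams are required to commute in the homotopy categories of $\mathrm{Fun}(C^{\otimes n},\Perf(R))$, for $n\leq3$.
\end{df}

A weak point extends to $\hC$, where it induces a symmetric monoidal functor on homotopy categories. Its right adjoint $F_*$ is conservative, commutes with colimits and satisfies the projection formula. The object $A_F=F_*R$ is a commutative monoid in $\Ho(\hC)$, and $\Gamma(A_F\otimes N)\simeq F(N)$.

\begin{lem}\label{lfin}
\begin{enumerate}
\item A weak point over a filtered colimit of cdgas comes from one of them.
\item Let $F$ and $F'$ be weak points over smooth cdgas $R$ and $R'$. Then $\pi_*F(A_{F'})=\pi_*\Gamma(A_F\otimes A_{F'})$ is a finite algebra over $\pi_*(R\otimes R')$.
\end{enumerate}
\end{lem}

\textit{Proof:} The category $\mathrm{Fun}(C^{\otimes n},\Perf(R))\simeq(C^{op})^{\otimes n}\otimes\Perf(R)$ commutes with filtered colimits in $R$. A weak point consists of finitely many objects, morphisms and equalities in the homotopy categories of these. This proves (1).

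The functor $\Gamma\circ m$ is corepresented by an object of $C\otimes C$. Consider the objects $Q\in C\otimes C$ for which $\pi_*\Hom(Q,A_F\boxtimes A_{F'})$ is finite over the noetherian ring $\pi_*(R\otimes R')$. They form a thick subcategory. It contains $G\boxtimes G$, for which we get $F(G)^\vee\otimes F'(G)^\vee$. So it contains every object, which proves (2). \hfill$\Box$

\begin{lem}\label{lnak}
Let $R$ be a smooth cdga. Let $D$ be a commutative monoid in $\Ho(\Mod_R)$, whose homotopy is finite over a finitely generated $\pi_0R$-algebra. Let $\mathfrak n$ be a maximal ideal of $\pi_0D$, and let $R\to\Lambda$ be the closed point below it. If $\pi_*(D\otimes_R\Lambda)_{\mathfrak n}$ is a product of copies of $\pi_*\Lambda$, then at $\mathfrak n$ the algebra $D$ is even and $\pi_0D$ is \'etale over $\pi_0R$.
\end{lem}

\textit{Proof:} Let $s_1,\dots,s_r$ be regular parameters at the point, and put
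$$D_i=\pi_*\big(D\otimes_RR/(s_1,\dots,s_i)\big)_{\mathfrak n}.$$
These are finite modules over the noetherian local ring $(\pi_0D)_{\mathfrak n}$. The module $D_i$ is an extension of the shifted $s_i$-torsion of $D_{i-1}$ by $D_{i-1}/s_i$. If $D_i$ is even, Nakayama's lemma shows that $D_{i-1}$ is even, and then $s_i$ is injective on it. By descending induction, $D_0$ is even and $(s_1,\dots,s_r)$ is a regular sequence on it. The quotient is local, hence equal to $\pi_*\Lambda$. So $\pi_0R\to\pi_0D$ is flat and unramified at $\mathfrak n$. \hfill$\Box$

\begin{df}
A \emph{chart} is a weak point $F$ over a smooth cdga, such that $A_F$ is separable. This means that the multiplication $A_F\otimes A_F\to A_F$ is the projection onto a direct factor, as a morphism of monoids in $\Ho(\hC)$.
\end{df}

Ramzi proved that a separable commutative monoid in the homotopy category of an additive symmetric monoidal $\infty$-category lifts, in an essentially unique way, to a commutative algebra \cite[Theorem B]{ra}. For a chart $F$, we can therefore regard $A_F$ as a commutative algebra in $\hC$.

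\begin{lem}\label{lchart}
Let $F$ be a chart over $R$, and let $A=A_F$.
\begin{enumerate}
\item For every weak point $F'$ over a smooth cdga $R'$, the algebra $F'(A)$ is even, and $\pi_0F'(A)$ is \'etale over $\pi_0R'$.
\item The cdga $\Gamma(A)$ is smooth, and $\Mod_A(\hC)\simeq\Mod_{\Gamma(A)}$.
\end{enumerate}
\end{lem}

\textit{Proof:} The homotopy of the fibre of $F'(A)$ at a closed point is a separable commutative superalgebra over $\CC$. It is therefore a product of copies of $\CC$, and (1) follows from lemmas \ref{lfin} and \ref{lnak}.

For (2), we have $\pi_*\Gamma(A)=\pi_*R$. Let $e\in\pi_0\Gamma(A\otimes A)=\pi_0F(A)$ be the separability idempotent. An $A$-module $N$ is the image of $e$ acting on $A\otimes N\simeq F_*F(N)$. Hence $N\simeq F_*(eF(N))$ and $\Gamma(N)\simeq eF(N)$. So $\Gamma$ is conservative on $A$-modules, which means that $A$ generates them. \hfill$\Box$

\begin{prop}\label{pchart}
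For each non-zero $M\in C$ there is a chart $F$ with $F(M)\neq0$.
\end{prop}

\textit{Proof:} By proposition \ref{pfib}, choose a point $x$ with $x(M)\neq0$. We shall construct a chart which specializes to $x$. \\

\textbf{Step 1: the formal neighbourhood.} The commutative algebra $P=x_*\Lambda$ is compact, since $\Hom(G,P)=x(G)^\vee$. Put $H^n=\Gamma(P^{\otimes n+1})$. As $\Mod_P(\hC)\simeq\Mod_\Lambda$, we have $H^0=\Lambda$ and $H^n\simeq(H^1)^{\otimes n}$. Moreover,
$$H=\pi_*H^1=\pi_*x(P)$$
is a finite-dimensional commutative Hopf superalgebra. In characteristic zero, such an algebra is a product of local factors indexed by a finite group $K$. The factor $H_e$ at the counit is the exterior algebra on a space $V$ of odd primitive elements. Let $r=\dim V$.

Let $H_e^\bullet$ be the cosimplicial cdga obtained by localizing each $H^n$ at its augmentation $H^n\to H^0$. Put $\widehat R=\Tot H_e^\bullet$. The second page of the Bousfield--Kan spectral sequence of $\widehat R$ is the cohomology of the coalgebra $H_e$. This is $\Sym(V)$, with $V$ in filtration $1$, and it lies in even total degrees. So the spectral sequence degenerates, and
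$$\pi_*\widehat R=\CC[[s_1,\dots,s_r]][u^{\pm1}],$$
where the symbols of the $s_i$ form a basis of $V$. Completing the morphism $\Lambda[s_1,\dots,s_r]\to\widehat R$ gives $\widehat R\simeq\CC[[s]]\Lambda$.

The morphism from the \v Cech nerve of $\widehat R\to\Lambda$ to $H_e^\bullet$ is an equivalence. It is enough to check this for $\Lambda\otimes_{\widehat R}\Lambda\to H_e^1$. Comparing the two spectral sequences, we see that the symbols of the $s_i$ are in the image. They generate $H_e$, and both sides have rank $2^r$.

Since $\Lambda$ is a perfect $\widehat R$-module, $\Tot\Mod_{H_e^\bullet}$ is then the category of $(s)$-complete $\widehat R$-modules \cite[Theorem 2.30]{mnn}. Base change gives a symmetric monoidal functor
$$C\longrightarrow\Tot\Mod_{H^\bullet}\longrightarrow\Tot\Mod_{H_e^\bullet}.$$
Its values are complete modules whose fibre at $\Lambda$ is perfect. By Nakayama's lemma for complete modules, applied to one $s_i$ at a time, they have finitely generated homotopy. So they are perfect, and we get a symmetric monoidal functor $\hat x:C\to\Perf(\widehat R)$ which specializes to $x$. \\

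\textbf{Step 2: approximation.} Let $F$ be a weak point over $B\Lambda$ which specializes to $x$ at a $\CC$-point of $B$. Then $P=F_*\Lambda$, and the counit is a morphism of monoids $\epsilon_F:F(P)\to\Lambda$. Its fibre is a morphism of algebras
$$\theta_F:H\longrightarrow\Tor^B(\CC,\CC)[u^{\pm1}],$$
which is compatible with base change in $B$. By construction, $\theta_{\hat x}$ is the projection $H\to H_e$.

By Popescu's theorem \cite{po}, $\CC[[s]]$ is a filtered colimit of smooth $\CC$-algebras. By lemma \ref{lfin}, $\hat x$ comes from a weak point $F$ over $B\Lambda$, with $B$ smooth. Let $\mathfrak m\subset B$ be the preimage of $(s)$. The composite
$$H_e\xrightarrow{\ \theta_F\ }\textstyle\bigwedge(\mathfrak m/\mathfrak m^2)[u^{\pm1}]\longrightarrow\bigwedge\big((s)/(s)^2\big)[u^{\pm1}]$$
is an isomorphism. In particular, $\mathfrak m/\mathfrak m^2\to(s)/(s)^2$ is surjective. Lift a basis of its kernel to $\mathfrak m$, divide $B$ by these elements, and localize. The new algebra $B$ is still smooth, and $\theta_F$ now identifies $H_e$ with $\Tor^B(\CC,\CC)[u^{\pm1}]$. \\

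\textbf{Step 3: separability.} By adjunction, the elements of $K$ are the endomorphisms of the monoid $P$ in $\Ho(\hC)$. They act on $H$ by translations, so they permute its local factors simply transitively. Hence the morphism
$$(\epsilon_F\circ F(g))_{g\in K}:F(P)\longrightarrow\Lambda^K$$
is an equivalence on the fibre at $\mathfrak m$. Both sides are perfect $B\Lambda$-modules, so it is an equivalence near $\mathfrak m$.

Let $D=F(A_F)$, and let $I$ be the kernel of the multiplication $\pi_*D\to\pi_*(B\Lambda)$. Let $\mathfrak n\subset\pi_0D$ be the preimage of $\mathfrak m$. The fibre of $D$ at $\mathfrak m$ is
$$x(A_F)\simeq\Gamma(P\otimes A_F)\simeq F(P).$$
Its localization at $\mathfrak n$ is a localization of $\Lambda^K$. By lemma \ref{lnak}, at $\mathfrak n$ the algebra $D$ is even and $\pi_0D$ is \'etale over $B$. The multiplication is a retraction of $B\to\pi_0D$, so $I_{\mathfrak n}=0$.

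Thus $I/I^2$ is a finite $\pi_*(B\Lambda)$-module which vanishes at $\mathfrak m$. After localizing $B$ again, we have $I=I^2$. As $I$ is finitely generated, it is generated by an idempotent. So $D\to B\Lambda$ is the projection onto a direct factor. Applying $F_*$, we find that $A_F\otimes A_F\to A_F$ is such a projection too. Hence $F$ is a chart. It specializes to $x$, so $F(M)\neq0$. \hfill$\Box$

\section{The stack of a tensor dg-category}

\begin{thm}\label{tgeo}
There are a periodic stack $\XX$, with $X$ smooth and proper, and a symmetric monoidal equivalence $C\simeq\Perf(\XX)$. More precisely, $\XX$ is given by $R^\bullet=\Gamma(A^{\otimes\bullet+1})$, where $A$ is a conservative finite product of algebras of charts.
\end{thm}

\textit{Proof:} \textbf{Step 1: boundedness.} We show that there is a conservative weak point $F_0$ over $B\Lambda$, with $B$ smooth.

Write the cdga $S$ of proposition \ref{pfib} as a filtered colimit of finite cell algebras. By lemma \ref{lfin}, the functor $C\to\Perf(S)$ comes from a weak point over a finite cell algebra $S'$. This weak point is conservative, because its base change to $S$ is. It is therefore enough to find a conservative morphism $S'\to B\Lambda$ with $B$ smooth.

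We argue by induction on the number of cells. Conservativity is preserved by base change, so we may assume that $S'$ is obtained from $B\Lambda$ by attaching one cell. If the attaching class is odd, then it is zero and $S'=B[y]\Lambda$.

If it is even, then $S'$ is the Koszul algebra of some $f\in B$. Cover the zero locus of $f$ by finitely many smooth affine locally closed subvarieties, and let $B'$ be the product of their rings. For each prime $\mathfrak p$ containing $f$, the $S'$-module $S'\otimes_B\kappa(\mathfrak p)$ is an extension of two shifts of $\kappa(\mathfrak p)\Lambda$. For the other primes it is zero. So if an $S'$-module $N$ is killed by base change to $B'\Lambda$, then $N\otimes_B\kappa(\mathfrak p)=0$ for all $\mathfrak p$. As $B$ is noetherian, this gives $N=0$ \cite{ne}. \\

\textbf{Step 2: a finite atlas.} Let $b$ be a closed point of $\Spec B$, and let $\Lambda_b$ be its residue field, viewed as a $B\Lambda$-module. The object $M=F_{0*}\Lambda_b$ is non-zero and compact. By proposition \ref{pchart}, there is a chart $F$ with $F(M)\neq0$. Then
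$$F_0(A_F)\otimes_{B\Lambda}\Lambda_b\simeq\Gamma(A_F\otimes M)\simeq F(M)\neq0.$$
By lemma \ref{lchart}, $\Spec\pi_0F_0(A_F)$ is \'etale over $\Spec B$, and its image contains $b$. Finitely many of these open images cover $\Spec B$. Let $A$ be the product of the corresponding algebras. Then $F_0(A)$ is faithfully flat. Since $F_0$ is conservative, so is $A$.

Put $R^\bullet=\Gamma(A^{\otimes\bullet+1})$. By lemma \ref{lchart}(2), the cdga $R^0$ is smooth, and $A\otimes-$ is a symmetric monoidal functor to $\Mod_{R^0}$. It sends $A$ to $R^1$. By lemma \ref{lchart}(1), $R^1$ is even, and $\pi_0R^1$ is \'etale over $\pi_0R^0$ through both cofaces. Moreover $R^n\simeq R^1\otimes_{R^0}\dots\otimes_{R^0}R^1$. So $R^\bullet$ defines a periodic stack $\XX$. By lemma \ref{lfin}, $\pi_0R^1$ is finite over $\pi_0R^0\otimes\pi_0R^0$. Hence $X$ is separated. \\

\textbf{Step 3: descent.} The functor
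$$\Phi:\hC\longrightarrow\Tot\Mod_{A^{\otimes\bullet+1}}(\hC)=\QCoh(\XX)$$
is conservative. Its right adjoint sends $N^\bullet$ to $\Tot N^\bullet$. For $M\in\hC$ we have
$$\Hom\big(G,\Tot(M\otimes N^\bullet)\big)\simeq\Gamma\big(\XX,\Phi(G^\vee\otimes M)\otimes N^\bullet\big),$$
and the right hand side commutes with colimits in $M$. The map $M\otimes\Tot N^\bullet\to\Tot(M\otimes N^\bullet)$ is an equivalence when $M$ is dualizable, hence for all $M$. Taking $M=A$ gives
$$A\otimes\Tot N^\bullet\simeq\Tot N^{\bullet+1}\simeq N^0.$$
So the counit of the adjunction is an equivalence. As $\Phi$ is conservative, it is an equivalence of categories. Passing to dualizable objects, we get $C\simeq\Perf(\XX)$. \\

\textbf{Step 4: properness.} Suppose that $X$ is not proper. It has a finite cover by a scheme, so there is a finite morphism $T\to X$ from a smooth curve which is not complete. Let $W$ be the local ring of the compactification of $T$ at a point at infinity, and let $E$ be its fraction field. After replacing $T$ by a finite cover, we may assume that $\Spec E\to X$ lifts to $\Spec\pi_0R^0$.

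Let $N$ be the residue field of $R^0\otimes_\CC E$ at this $E$-point, given by a Koszul complex. By restriction of scalars, we view it as an object of
$$\Mod_W(\hC)\simeq\Tot\Mod_{R^\bullet\otimes_\CC W}.$$
It is even, and $\pi_0N$ is the direct image of the structure sheaf along $\Spec E\to X\times\Spec W$. This morphism is finite, being the composite of the closed immersion $\Spec E\to T\times\Spec W$ with a finite morphism. So $N$ is dualizable, and hence compact.

Since $C$ is proper, $\Gamma$ takes compact objects of $\Mod_W(\hC)$ to perfect $W\Lambda$-modules. But $\Gamma(N)=E\Lambda$ is not perfect. This is a contradiction. \hfill$\Box$ \\

Together with proposition \ref{pdeq}, this proves theorem \ref{ti2}.

\section{Application: the vacua of field theories}

Let $Z$ be a field theory of dimension $d$. \\

\textbf{Brane operations:} Send a compact oriented $(d-1)$-manifold to its boundary, and an embedding to the closure of its complement. This defines a symmetric monoidal functor to the cobordism category. If $N$ is a closed oriented manifold of dimension $d-2-k$, then $N\times D^{k+1}$ is an $E_{k+1}$-algebra under embeddings. So $Z(N\times S^k)$ is $E_{k+1}$-monoidal.

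\begin{lem}\label{ltft}
For $k\geq1$, the dg-category $Z(N\times S^k)$ is saturated and rigid. There is a natural equivalence $\Hom(M,\un)\simeq\Gamma(M)^\vee$.
\end{lem}

\textit{Proof:} In the oriented cobordism category, the reverse of a cobordism is both left and right adjoint to it \cite{lur}. So the functor attached to any cobordism has a colimit preserving right adjoint, and it preserves compact objects. For the two bent cylinders, this says that $Z(N\times S^k)$ is smooth and proper. For $N\times D^{k+1}$, it says that $\un$ is compact, and that $\Gamma$ is also left adjoint to the unit functor. This gives the stated duality.

By \cite[Chapter 1, \S9]{gr}, rigidity follows once $m^R$ is a functor of bimodules. So we must see that the canonical map
$$(m\otimes\mathrm{id})(\mathrm{id}\otimes m^R)\longrightarrow m^Rm$$
and its mirror image are invertible. This map comes from the product of $N$ with a cobordism made of two handles. The unit of the adjunction is a $1$-handle and the counit is a $2$-handle. The attaching circle of the second runs once over the first, so the two handles cancel. \hfill$\Box$

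\begin{lem}\label{lcy}
Let $C\simeq\Perf(\XX)$ be as in theorem \ref{tgeo}.
\begin{enumerate}
\item If $I$ is the kernel of $\pi_*\varepsilon:\pi_*L\to\OO_X[u^{\pm1}]$, then $I/I^2$ is $\Omega^1_X$, placed in odd degree. The fibre of $L$ at a closed point $x$ has homotopy the Hopf algebra $H$ of proposition \ref{pchart}, and the group $K$ is the stabilizer of $x$.
\item If $\Hom(M,\un)\simeq\Gamma(M)^\vee$ naturally in $M$, then $X$ has trivial canonical bundle.
\end{enumerate}
\end{lem}

\textit{Proof:} By the projection formula, the restriction of $\Delta$ to $R^0\otimes R^0$ is $\Gamma(A\otimes A)=R^1$. So $\Delta$ is even, and $\pi_0\Delta=\delta_*\OO_X$, where $\delta$ is the diagonal of $X$. The restriction of $L$ to $R^0$ is $R^1\otimes_{R^0\otimes R^0}R^0$. Its fibre at $x$ is $\Gamma(x_*\Lambda\otimes x_*\Lambda)$, whose points are the automorphisms of $x$. The factor of $L$ through which $\varepsilon$ passes is $R^0\otimes_{R^0\otimes R^0}R^0$. Its $\Tor$ spectral sequence starts from the exterior algebra on $\Omega^1$. This algebra is generated by permanent cycles, so the spectral sequence degenerates. This proves (1).

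For (2), we may assume that $X$ is connected, of dimension $n$. The duality also holds in $C\otimes C$. For $Q\in C\otimes C$ we get
$$\Hom(Q,\Delta^\vee)\simeq\Gamma(Q\otimes\Delta)^\vee\simeq\Gamma(mQ)^\vee\simeq\Hom(mQ,\un)\simeq\Hom(Q,\Delta).$$
Hence $\Delta^\vee\simeq\Delta$. The homotopy sheaves of $\Delta^\vee$ are given by $\mathcal Ext^n(\delta_*\OO_X,\OO)=\delta_*K_X^{-1}$, in degree $-n$ modulo $2$. So $\delta_*K_X^{-1}\simeq\delta_*\OO_X$. Pushing forward to the first factor gives $K_X\simeq\OO_X$. \hfill$\Box$ \\

\textbf{Dimension at least four:} A smooth and proper Deligne--Mumford stack is dominated by a smooth projective variety, through a generically finite morphism. Its cohomology therefore has a Hodge decomposition, compatible with products, and its holomorphic forms are closed.

\begin{lem}\label{lhodge}
Let $Y$ be a connected smooth proper Deligne--Mumford stack of dimension $n$, with trivial canonical bundle. The product
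$$H^0(\Omega^p_Y)\times H^0(\Omega^{n-p}_Y)\longrightarrow H^0(K_Y)\simeq\CC$$
is a perfect pairing.
\end{lem}

\textit{Proof:} Its complex conjugate is $H^p(\OO_Y)\times H^{n-p}(\OO_Y)\to H^n(\OO_Y)$, which is Serre duality. \hfill$\Box$

\begin{thm}\label{tflat}
Let $d\geq4$. Then $Z(S^{d-2})\simeq\Perf(\XX)$, where $X$ is smooth and proper with trivial canonical bundle. If $d\geq5$, or if $d=4$ and $Z(S^1\times S^1)$ is unipotent, then each component of $X$ has a finite \'etale cover by an abelian variety.
\end{thm}

\textit{Proof:} The category $C=Z(S^{d-2})$ is $E_3$-monoidal. So the first assertion follows from lemma \ref{ltft}, theorem \ref{ti2} and lemma \ref{lcy}. We prove the second one. \\

\textbf{Step 1: a fibration over $X$.} Let $D=Z(S^1\times S^{d-3})$. The inclusion $D^1\times D^{d-2}\subset S^1\times D^{d-2}$ is a morphism of $E_{d-2}$-algebras. It gives an $E_{d-2}$-monoidal functor $\phi:C\to D$, whose right adjoint $\phi^R$ comes from the reversed cobordism. Both $\phi^R(\un)$ and $L=mm^R(\un)$ are the value of $Z$ on $S^1\times S^{d-2}$ with a disk removed. Hence
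$$\phi^R(\un)\simeq L.$$

By our assumption, $D$ is $E_3$-monoidal or unipotent. Proposition \ref{pdeq} makes $\phi$ symmetric monoidal. By theorem \ref{tgeo} and lemma \ref{lcy}, $C$ and $D$ come from periodic stacks whose underlying stacks $X$ and $Y$ are smooth and proper, with trivial canonical bundles. Let $A$ and $A'$ be the algebras defining their atlases.

Apply lemma \ref{lchart}(1) to the composite $\hC\to\widehat D\to\Mod_{\Gamma(A')}$. It shows that $\phi(A)$ is even, and that it defines an affine \'etale morphism to $Y$. This morphism is surjective: for a point $y$ of $C$ we have $y(A)=\Gamma(A\otimes y_*\Lambda)\neq0$, as $A$ is conservative. The \v Cech nerve of this cover maps to $\Spec\pi_0R^\bullet$, with cartesian squares. So it descends to a morphism
$$f:Y\longrightarrow X.$$
We have $\Gamma(A\otimes\phi^R\un)\simeq\Gamma(\phi(A))$. The descent spectral sequence therefore gives a finite spectral sequence of coherent sheaves on $X$,
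$$R^pf_*\OO_Y[u^{\pm1}]\Longrightarrow\pi_*L.$$
It splits according to the connected components of $Y$. \\

\textbf{Step 2: the fibration is isotrivial.} Replace $X$ by one of its components, of dimension $n$, with volume form $v$. Let $f_i:Y_i\to X$ be a component of $Y$ which dominates $X$. Then $f_i^*v\neq0$. By lemma \ref{lhodge}, there is a holomorphic form $\sigma$ such that $f_i^*v\wedge\sigma$ is a volume form on $Y_i$. In particular $f_i^*v$ vanishes nowhere, so $f_i$ is smooth.

For a local $1$-form $\beta$ on $Y_i$, let $\beta'\in f_i^*\Omega^1_X$ be the unique element such that
$$\beta'\wedge\tau\wedge\sigma=\beta\wedge\tau\wedge\sigma\qquad\text{for all }\tau\in f_i^*\Omega_X^{n-1}.$$
Then $\beta\mapsto\beta'$ is a retraction of $f_i^*\Omega^1_X\to\Omega^1_{Y_i}$. So the Kodaira--Spencer class of $f_i$ vanishes, and the Hodge filtration on $R^pf_{i*}\CC$ is horizontal.

Over some non-empty \'etale $X$-scheme, $Y_i$ is dominated by a smooth projective family. So the variation of Hodge structure $R^pf_{i*}\mathbb{Q}$ is polarizable there. Its Hodge metric is flat and its monodromy preserves a lattice, so the monodromy is finite. The fundamental group of this scheme has an image of finite index in that of $X$. Hence there is a connected finite \'etale cover $X'\to X$ on which all the bundles $R^pf_{i*}\OO_{Y_i}$, for all dominant components $Y_i$, are trivial. \\

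\textbf{Step 3: conclusion.} On $X'$, any morphism between trivial bundles is constant. So the dominant components contribute to $\pi_*L$ an iterated extension of trivial bundles. The other components contribute torsion sheaves. By lemma \ref{lcy}, $\Omega^1_{X'}$ is a quotient of $\pi_1L$. It is torsion free, so it is a quotient of an iterated extension of trivial bundles. Every non-zero quotient of such an extension has a non-zero section.

Since $K_{X'}$ is trivial, lemma \ref{lhodge} says that $H^0(\Omega^1_{X'})$ and $H^0(T_{X'})$ are in perfect duality. So there is a splitting
$$\Omega^1_{X'}\simeq\big(H^0(\Omega^1_{X'})\otimes\OO\big)\oplus\mathcal F,\qquad H^0(\mathcal F)=0.$$
By the previous paragraph, $\mathcal F=0$. Thus $\Omega^1_{X'}$ is trivial.

The stabilizers of $X'$ then act trivially on the tangent spaces, so $X'$ is a gerbe over a smooth proper algebraic space $X''$. The cotangent bundle of $X''$ is trivial, so its Albanese map is \'etale and $X''$ is an abelian variety. As $\pi_2(X'')=0$, the fundamental group of $X'$ is an extension of the lattice $\pi_1(X'')$ by the finite stabilizer. It contains a lattice of finite index. The corresponding cover of $X'$ is an abelian variety. \hfill$\Box$ \\

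\textbf{Dimension three:} It remains to prove the converse to the Rozansky--Witten construction.

\begin{thm}\label{trw}
Let $d=3$, and assume that $C=Z(S^1)$ is unipotent. Then $C\simeq\Perf(\XX)$, where $X$ is a smooth and proper algebraic space. The endomorphism $t$ of proposition \ref{pdeq} defines a non-degenerate bivector field on $X$, whose inverse is a holomorphic symplectic form.
\end{thm}

\textit{Proof:} By lemma \ref{ltft}, proposition \ref{pdeq} and theorem \ref{tgeo}, we have $C\simeq\Perf(\XX)$ with $X$ smooth and proper. \\

\textbf{Step 1: the Hopf link.} The object $L$ is the value of $Z$ on the torus with one boundary circle, and $L\otimes L$ is the value on $\Delta\boxtimes\Delta$ of the functor
$$(M_1,M_2,M_3,M_4)\longmapsto(M_1\otimes M_2)\otimes(M_3\otimes M_4).$$
Let $\beta$ be the automorphism of this functor given by the pure braid which links the two middle strands once. Put
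$$\omega=(\varepsilon\otimes\varepsilon)\circ\beta:L\otimes L\longrightarrow\un.$$
The corresponding cobordism is the exterior of the Hopf link, with a tunnel removed along an arc joining the two components. This is the product of the punctured torus with an interval. So $\omega$ is the evaluation map of a self-duality of $L$, as in \cite{kl}.

Thus $\omega$ induces an equivalence from $L$ to the internal hom object of maps from $L$ to $\un$. This property depends only on the product functor. So $\omega$ is also a perfect pairing for the symmetric structure. \\

\textbf{Step 2: non-degeneracy at a point.} Let $x$ be a closed point of $X$, with $P=x_*\Lambda$ and $H=\pi_*x(L)$. The algebra $E=\pi_*\End(x)$ of natural endomorphisms of $x$ is the dual Hopf superalgebra of $H$. It has dimension $|K|\cdot2^{\dim X}$, where $K$ is the stabilizer of $x$. By lemma \ref{lcy}, its primitive elements form the tangent space $T_x$, placed in odd degree.

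The endomorphism $x(t)$ is an element $\tau_x$ of $E\otimes E$. By proposition \ref{pdeq}(1), it is primitive in each variable and symmetric. Since $T_x$ is odd, this means that $\tau_x\in\bigwedge^2T_x$. Let $W\subset T_x$ be the smallest subspace such that $\tau_x\in\bigwedge^2W$.

For $M\in C$, the evaluation map is adjoint to a morphism $M^\vee\boxtimes M\to\Delta$. This gives $i_M:M^\vee\otimes M\to L$, with $\varepsilon i_M=\mathrm{ev}$. The map $x(i_M)$ sends a covector and a vector to the corresponding matrix coefficient of the $H$-comodule $\pi_*x(M)$. For $M=P$ this comodule is $H$ itself, so $x(i_P)$ is surjective. By naturality,
$$\omega\circ(i_P\otimes i_P)=(\mathrm{ev}\otimes\mathrm{ev})\circ\beta_{P^\vee,P,P^\vee,P}.$$
By proposition \ref{pdeq}(2), $\beta$ is a polynomial in the $t_{ij}$, and each $x(t_{ij})$ acts through $\tau_x$. The subalgebra $\bigwedge W\subset E$ is stable under the antipode. It follows that the pairing $x(\omega)\in E\otimes E$ lies in $\bigwedge W\otimes\bigwedge W$.

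This pairing is perfect by step 1, so $E=\bigwedge W$. Comparing dimensions, we find that $K$ is trivial and that $W=T_x$. Hence $X$ is an algebraic space, and each $\tau_x$ is non-degenerate. \\

\textbf{Step 3: the symplectic form.} As $X$ is an algebraic space, $\pi_*L$ is locally the exterior algebra on $\Omega^1_X$. In particular it is locally free. The morphism
$$(\varepsilon\otimes\varepsilon)\circ t_{23}:L\otimes L\longrightarrow\un$$
induces a pairing on $\pi_*L$, whose fibre at $x$ is $\tau_x$ up to a fixed sign. Since $X$ is reduced, this pairing factors through $\Omega^1_X\otimes\Omega^1_X$. So the $\tau_x$ are the values of an algebraic bivector field, which is non-degenerate by step 2. Its inverse is a holomorphic $2$-form. This form is closed, because $X$ is proper. \hfill$\Box$

\end{document}
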